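\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\wK}{\widetilde K}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Split Monge--Amp\`ere metrics and metric collapse]{Singular split Monge--Amp\`ere metrics and the metric collapse conjecture for projective Calabi--Yau hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Zharkov introduced singular solutions of the split Monge--Amp\`ere equation as conjectural local models for collapsed Calabi--Yau manifolds. We determine exactly when such a solution defines a metric across its discriminant. We then prove the Gross--Wilson and Kontsevich--Soibelman conjecture for the hypersurfaces $z_0\cdots z_{n+1}=qP(z)$ in every dimension, with $P$ generic or Fermat. The limit is homeomorphic to $S^n$ and its singular set has Hausdorff dimension $n-2$. Near each singular point the limit is one of Zharkov's models, with at most logarithmic blow-up.
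\end{abstract}
\maketitle

\section{Introduction}

The metric collapse conjecture \cite{GW,KS} concerns maximally degenerating Calabi--Yau $n$-folds with holonomy $SU(n)$, rescaled to bounded diameter. It predicts a Gromov--Hausdorff limit that is homeomorphic to $S^n$ and is an integral affine Monge--Amp\`ere manifold outside a set of Hausdorff codimension at least two.

Zharkov \cite{Z} proposed local models for the singularities of the limit. His Theorem 4.2 identifies them with Monge--Amp\`ere manifolds \emph{away from the discriminant}. His convergence statement, Corollary 3.2, depends on an unproved exponential decay conjecture. We treat the models across the discriminant, and we prove unconditionally that they describe the collapse of projective hypersurfaces.

\subsection*{The local theorem}
Let $(s,t)\in\R^{n_1}\times\R^{n_2}$, with $n_1,n_2\ge1$ and $n=n_1+n_2$. Let $h(s)$ and $k(t)$ be the support functions of polytopes $\tau$ and $\sigma$; in \cite{Z} these are lattice simplices. Let $\Pi_h,\Pi_k$ be their corner loci and put $D=\Pi_h\times\Pi_k$.

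A \emph{$(\sigma,\tau)$-solution} on a domain $R$ is a pair $V,W$ of positive definite symmetric matrix functions, smooth on $R\setminus D$ and locally integrable on $R$, with the following properties. Locally on $R\setminus D$ there is a function $F$ with
\[
V=F_{ss},\qquad W=-F_{tt},\qquad \det V=\det W,
\]
and, as distributions on $R$,
\begin{equation}\label{eq:dist}
\partial_{s_a}\partial_{s_b}W^{ij}+\partial_{t_i}\partial_{t_j}V^{ab}=-h_{ab}(s)\,k_{ij}(t).
\end{equation}
This is Zharkov's equation in components, with the sign of \cite[\S3.3]{Z}. The metric is $g=V\,ds^2+W\,dt^2$. Let $d$ be its length distance on $R\setminus D$.

By Lemma \ref{lem:K}, near every point of $R$ there is a Lipschitz function $K$ with $K_{ss}=V$ and $\wK_{tt}=-W$, where $\wK=K+hk$. It is unique up to functions affine in $s$ and in $t$ separately. Call the solution \emph{strict} if every $K(\cdot,t)$ is strictly convex and every $\wK(s,\cdot)$ is strictly concave. This condition only concerns segments contained in $D$.

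\begin{thmA}
For every $(\sigma,\tau)$-solution, $d$ extends to a continuous pseudometric on $R$. The following are equivalent:
\begin{enumerate}
\item[(i)] the solution is strict;
\item[(ii)] near every point of $R$ there is $c>0$ with $V\ge c$ and $W\ge c$;
\item[(iii)] $d$ is a metric on $R$.
\end{enumerate}
When they hold, $d$ induces the usual topology of $R$.
\end{thmA}

\subsection*{The global theorem}
Let $n\ge2$ and let $P$ be homogeneous of degree $n+2$ in $z_0,\dots,z_{n+1}$. Assume that $P$ is \emph{admissible} \cite{HJMM}: on every proper coordinate subspace of $\mathbb P^{n+1}$ it is nonzero and defines a smooth, possibly empty, hypersurface. Generic polynomials and the Fermat polynomial are admissible. For small $q\neq0$ put
\[
X_q=\{z_0\cdots z_{n+1}=qP(z)\}\subset\mathbb P^{n+1},\qquad \lambda=-\log|q|.
\]
After rescaling the $z_j$ and $q$, we may assume that each $z_j^{n+2}$ has coefficient $1$ in $P$. Let $\omega_q\in\frac{2\pi}\lambda c_1(\mathcal O(1))$ be the Ricci-flat K\"ahler metric, $d_q$ its distance and $\mu_q$ its normalized volume. Let
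\[
B=\Big\{x\in\R^{n+2}:\ \min_i x_i=0,\ \sum_i x_i=1\Big\}\cong S^n.
\]
Let $\Sigma\subset B$ be the set where $\min x_i$ and $\max x_i$ are both attained at least twice. The manifold $B^\circ=B\setminus\Sigma$ has an integral affine structure and a smooth Monge--Amp\`ere metric $g$ \cite{HJMM,AH,AHJMM}, recalled in \S\ref{sec:B}. Let $d$ be its distance and $\nu$ its normalized volume.

\begin{thmB}
\leavevmode
\begin{enumerate}
\item The completion of $(B^\circ,d)$ is $B$ with its usual topology. The Hausdorff dimension of $(\Sigma,d)$ is $n-2$.
\item Each point of $\Sigma$ has a topological chart $(s,t)$, smooth off $\Sigma$, in which $\Sigma=D$ and $g$ comes from a strict $(\sigma,\tau)$-solution. Here $\tau$ and $\sigma/(n+2)$ are unimodular simplices. Near that point, with Euclidean distances taken in $(s,t)$,
\[
c|p-p'|\le d(p,p')\le C|p-p'|\log\frac1{|p-p'|},\qquad
c\le V,W\le C\log^2\frac1{\operatorname{dist}(\cdot,D)}.
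\]
\item As $q\to0$, $(X_q,d_q,\mu_q)\to(B,d,\nu)$ in the measured Gromov--Hausdorff sense.
\item Over compact subsets of $B^\circ$, in the logarithmic charts of \S\ref{sec:reg}, $\omega_q$ converges smoothly to the semi-flat metric of $g$. Its $m$-th Fourier mode along the torus fibres is bounded by $Ce^{-c\lambda|m|}$, for all $m\in\Z^n$.
\end{enumerate}
\end{thmB}

Parts (1) and (3) are the metric collapse conjecture for these families, including the quintic threefold.

\subsection*{Previous results and what is new}
Gross and Wilson \cite{GW} proved the collapse for generic elliptic K3 surfaces. In dimension three, Li \cite{L2} constructed local Ooguri--Vafa type metrics from Zharkov's ansatz.

For the Fermat family, Li \cite{L1} obtained subsequential convergence to the completion of a Monge--Amp\`ere metric on a dense open subset of $B$. He left open whether the limit is a sphere. Hultgren, Jonsson, Mazzon and McCleerey \cite{HJMM} solved the real equation on $B$ and treated the generic region for admissible $P$. Special Lagrangian fibrations on the generic region now exist for all polarized maximal degenerations, by \cite{L3} and the theorem of Blum and Liu quoted there. That result does not determine the topology or the singular set of the limit.

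Andreasson and Hultgren \cite{AH} proved that $g$ is smooth on $B^\circ$. The best result I know on its completion is \cite[Theorem C]{AHJMM}: there is a H\"older surjection from $B$ onto the completion, and it is injective if $n\le2$. Injectivity for $n\ge3$ is left open there. For $n=2$ the asymptotics at $\Sigma$ were found in \cite{JMPS}.

The main new results are Theorem A and parts (1) and (2) of Theorem B for $n\ge3$. To my knowledge they give the first cases of the full conjecture with holonomy $SU(n)$, $n\geq3$. Parts (3) and (4) extend Li's convergence results to all admissible $P$ over all of $B^\circ$, and add the decay of Fourier modes. Their proof follows Li's strategy of combining uniform convergence of potentials with Savin's theorem.

We do not prove Zharkov's Conjecture 3.1, which asks for Gibbons--Hawking metrics converging to an arbitrary prescribed solution. We prove its intended application to projective hypersurfaces without it. The powers of the logarithm in (2) are not claimed to be optimal.

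\section{Proof of Theorem A}

\subsection{The potential}
\begin{lemma}\label{lem:K}
Near each point of $R$, a $(\sigma,\tau)$-solution has a Lipschitz potential $K$ such that $K$ is smooth on $\{t\notin\Pi_k\}$, $\wK=K+hk$ is smooth on $\{s\notin\Pi_h\}$, and each serves as a local potential $F$ on its set. Conversely, a continuous $K$ with these properties defines a $(\sigma,\tau)$-solution.
\end{lemma}

\begin{proof}
Work on a product of balls $S\times T\Subset R$. Let $A$ be the orthogonal projection onto affine functions of $s$, with respect to a fixed nonzero weight $0\le w\in C_c^\infty(S)$. It acts on distributions on $S\times T$ and commutes with $\partial_t$.

For $t\notin\Pi_k$, the matrix $V(\cdot,t)$ is the Hessian of a unique $K_1(\cdot,t)$ with $AK_1=0$. By Poincar\'e's inequality, $K_1\in L^1(S\times T)$. Similarly $-W=(K_2)_{tt}$ with $K_2\in L^1$. By \eqref{eq:dist}, $G=K_2-K_1-hk$ satisfies $G_{sstt}=0$. Hence $(1-A)G$ is affine in $t$. Put $K=K_1+AG$. Then $\wK=K_2-(1-A)G$, so $K_{ss}=V$ and $\wK_{tt}=-W$.

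On $\{t\notin\Pi_k\}$ we have $K_{tt}=-W$. There the Euclidean Laplacian of $K$ is smooth, so $K$ is smooth. Likewise $\wK$ is smooth on $\{s\notin\Pi_h\}$.

For fixed $s\notin\Pi_h$, the function $K(s,\cdot)$ is continuous on $T$. Apply this to the vertices and one interior point of a generic simplex around a given point of $S$. It follows that the convex functions $K(\cdot,t)$, $t\notin\Pi_k$, are locally bounded, hence locally Lipschitz, locally uniformly in $t$. The same holds for the concave functions $\wK(s,\cdot)$. So $K$ extends to a locally Lipschitz function.

Conversely, given $K$, convexity and Fubini's theorem show that $V,W$ are locally integrable and that $K_{ss}=V$ and $\wK_{tt}=-W$ as distributions. This gives \eqref{eq:dist}.
\end{proof}

The setting is symmetric under $(s,t,h,k,K)\mapsto(t,s,k,h,-\wK)$.

\subsection{Two lemmas}
For a local potential $F$, put
\[
\xi=(F_s,t),\qquad u=s\cdot F_s-F.
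\]
This is the partial Legendre transform of \cite[Lemma 4.1]{Z}. In the coordinates $\xi$ we have $Du=(s,-F_t)$, $g=D^2u$ and $\det D^2u=1$. Since the cofactor matrix is divergence free, the Laplacian of $g$ is $\Delta=u^{ij}\partial_i\partial_j$. Hence
\begin{equation}\label{eq:harm}
s,\ t,\ F_s,\ F_t\ \text{ are harmonic},\qquad \Delta u=n,\qquad d\!\vol_g=\det V\,ds\,dt.
\end{equation}

The next inequality comes from Pogorelov's computation. A related Jacobi inequality was used by Yuan \cite{Yu} to reprove Pogorelov's estimate.

\begin{lemma}\label{lem:jac}
Let $u$ be smooth and convex, with $\det D^2u$ a positive constant. For a constant vector $e\ne0$ let $f=u_{ee}=|\nabla u_e|^2$. Then $\Delta f^{-1/(n-1)}\le0$.
\end{lemma}

\begin{proof}
After scaling $e$ and changing coordinates linearly, we may assume that $D^2u=I$ at the given point and $e=e_1$. Differentiating the equation gives $\sum_i u_{1ii}=0$ and $\Delta f=\sum_{i,j}u_{1ij}^2$. By Cauchy--Schwarz, $\sum_{i>1}u_{1ii}^2\ge u_{111}^2/(n-1)$. Thus
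\[
\Delta f\ge\frac n{n-1}u_{111}^2+2\sum_{j>1}u_{11j}^2\ge\frac n{n-1}|\nabla f|^2 .
\]
As $f=1$ at the point, this is the claim.
\end{proof}

\begin{lemma}\label{lem:cap}
On a small product of balls $R'$ around any point of $R$, there are smooth functions $0\le\chi_j\le1$, vanishing near $D$, with $\chi_j\to1$ almost everywhere and $\int_{R'}|\nabla\chi_j|^2d\!\vol_g\to0$.
\end{lemma}

\begin{proof}
The set $D$ lies in finitely many subspaces, each of the form $\{s_1=t_1=0\}$ after orthogonal changes of $s$ and of $t$. Taking products of cutoffs, it suffices to treat one of them. For $\chi=\chi(s_1,t_1)$, Cramer's rule and $\det V=\det W$ give
\[
|\nabla\chi|^2d\!\vol_g=\big(\chi_{s_1}^2\det V'+\chi_{t_1}^2\det W'\big)\,ds\,dt .
\]
Here the prime deletes the first row and column, and an empty determinant is $1$.

Write $s=(s_1,s')$. For fixed $s_1$ and $t\notin\Pi_k$, the integral $\int\det V'\,ds'$ is the volume of the gradient image of the convex function $s'\mapsto K(s_1,s',t)$. It is uniformly bounded because $K$ is Lipschitz. The same applies to $W'$. Therefore
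\[
\int_{R'}|\nabla\chi|^2d\!\vol_g\le C\int_{\R^2}(\chi_{s_1}^2+\chi_{t_1}^2)\,ds_1dt_1.
\]
Now use the usual logarithmic cutoffs in the plane.
\end{proof}

\subsection{Proof that (i) implies (ii)}
Translate a given point $(s^0,t^0)\in D$ to the origin. Locally $h(s^0+s)=h(s^0)+h'(s)$ and $k(t^0+t)=k(t^0)+k'(t)$, where $h',k'$ are support functions of faces. Replacing $(h,k,K)$ by $(h',k',K+h(s^0)k')$ preserves $V$, $W$, strictness and the properties in Lemma \ref{lem:K}. So we may assume that $h$ and $k$ are positively homogeneous about our point. Subtracting an affine function of $t$, we may also assume
\[
K(0,0)=0,\qquad K(0,t)=\wK(0,t)<0\quad(t\neq0).
\]

Euler's identity $s\cdot h_s=h$ shows that $s\cdot K_s-K=s\cdot\wK_s-\wK$ where both are smooth. These expressions therefore define a \emph{single-valued} smooth function $u$ on the complement of $D$, with $\Delta u=n$. Since $K$ is Lipschitz, $u\to0$ at the origin. Convexity gives $K(s/2,t)\ge K(s,t)-\frac12s\cdot K_s(s,t)$, so
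\[
u\ge u_-:=\big[K(s,t)-2K(s/2,t)+K(0,t)\big]-K(0,t).
\]
The function $u_-$ is continuous. By strictness it is positive away from the origin.

Fix a small Euclidean ball $U$ of radius $r$ about the origin, and $\delta>0$ with $u_-\ge3\delta$ on $\partial U$. For a coordinate $s_a$ put
\[
f=|\nabla s_a|^2=(V^{-1})_{aa},\qquad b=\delta-u+\delta r^{-2}s_a^2,\qquad w=\varepsilon b-f^{-1/(n-1)}.
\]
On $U\setminus D$ we have $b\le2\delta$, and $b<0$ near $\partial U$. Also $\Delta b=-n+2\delta r^{-2}f$ by \eqref{eq:harm}.

Where $w>0$ we have $f>(2\varepsilon\delta)^{1-n}$. Fix $\varepsilon>0$ so small that this forces $\Delta b\ge0$. By Lemma \ref{lem:jac}, $\Delta w\ge0$ on $\{w>0\}$. The function $\chi_j^2w_+$ has compact support in $U\setminus D$. Using it as a test function gives
\[
\int_U\chi_j^2|\nabla w_+|^2\le4\int_U w_+^2|\nabla\chi_j|^2\le16\varepsilon^2\delta^2\int_U|\nabla\chi_j|^2\longrightarrow0.
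\]
So $w_+$ is constant on the connected set $U\setminus D$. It vanishes near $\partial U$, hence everywhere.

Near the origin $b\ge\delta/2$, so $f\le(\varepsilon\delta/2)^{1-n}$ there. Summing over $a$ bounds $V^{-1}$. By symmetry $W^{-1}$ is bounded too.

\subsection{The remaining assertions}
For $t\notin\Pi_k$, Cauchy--Schwarz along a segment gives
\begin{equation}\label{eq:seg}
d\big((s,t),(s',t)\big)^2\le(s'-s)\cdot\big(K_s(s',t)-K_s(s,t)\big).
\end{equation}
The symmetric inequality holds in the $t$ direction. Two generic nearby points are joined by two such segments, so locally $d(p,p')\le C|p-p'|^{1/2}$. Hence $d$ extends continuously to $R\times R$.

If (ii) holds, each $p$ has constants $c,r>0$ with $d(p,p')\ge c\min(|p-p'|,r)$ for all $p'$. This gives (iii) and the statement about the topology.

Finally, suppose that (i) fails. By symmetry, assume that $K(\cdot,t^0)$ is affine on an open segment containing $s\ne s'$. Let $t\to t^0$ with $t\notin\Pi_k$. The derivatives of the convex functions $K(\cdot,t)$ along the segment converge to a constant. So the right side of \eqref{eq:seg} tends to zero, and $d((s,t^0),(s',t^0))=0$. Thus (iii) fails. \qed

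\section{The metric on the sphere}\label{sec:B}

Let $F_j\subset B$ be the open facet where $x_j$ is the only zero coordinate. Let $S_i\subset B$ be the open star where $x_i$ is the only maximal coordinate. The sets $O_i=S_i\cup\bigcup_{j\ne i}F_j$ cover the connected manifold $B^\circ$, and they overlap only inside open facets. For any $j\ne i$, the functions
\[
\xi_\alpha=x_j-x_\alpha\qquad(\alpha\ne i,j)
\]
are integral affine coordinates on $O_i$. The measure $d\xi$ has total mass $\vol B=(n+2)/n!$.

We use the following results of \cite{AHJMM}: Theorems A, B and 3.1, and Step 1 of the proof of Theorem B. We state them in barycentric coordinates, in which the pairing of that paper is $1-(n+2)\,x\cdot y$. There are continuous permutation-invariant functions $\varphi,\varphi^*$ on $B$ and a measure-preserving homeomorphism $x\mapsto y=y(x)$ of $B$ such that:
\begin{enumerate}
\item[(F1)] $\varphi(x)+\varphi^*(y')+x\cdot y'\ge0$ for all $x,y'\in B$, with equality exactly when $y'=y(x)$.
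\item[(F2)] $x_i$ is maximal if and only if $y_i=0$, and $x_j=0$ if and only if $y_j$ is maximal.
\item[(F3)] $u=\varphi+x_j$ is a smooth function of $\xi$ on $O_i$, with $D^2u>0$ and $\det D^2u=1$.
\end{enumerate}
The metric is $g=D^2u$. Differentiating (F1) at a point of equality and using (F2) gives
\begin{equation}\label{eq:grad}
\partial u/\partial\xi_\alpha=y_\alpha-y_i\qquad\text{on }S_i\cup F_j.
\end{equation}

\begin{prop}\label{prop:chart}
Near each $p\in\Sigma$, the metric $g$ comes from a strict $(\sigma,\tau)$-solution in a chart of the kind described in Theorem B(2).
\end{prop}

\begin{proof}
\emph{Coordinates.} Let $I$ be the set of indices where $p_i$ is maximal. Relabel so that $0\in I$ and $p_1=0$. Work in a neighbourhood where $x_\alpha>x_\beta$ for all $\alpha\in I$ and $\beta\notin I$. Put
\[
s_\alpha=y_\alpha-y_0\quad(\alpha\in I),\qquad t_\beta=x_1-x_\beta\quad(\beta\notin I).
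\]
Omitting $s_0=t_1=0$ leaves $n$ functions. By (F2),
\[
h(s):=\max_{\alpha\in I}(-s_\alpha)=y_0,\qquad k(t):=(n+2)\max_{\beta\notin I}t_\beta=(n+2)x_1 .
\]
So $s$ determines $(y_\alpha)_{\alpha\in I}$, and $t$ determines $(x_\beta)_{\beta\notin I}$. If $x$ and $x'$ have the same $(s,t)$, then $(x-x')\cdot(y-y')=0$. But (F1) implies that this product is negative when $x\ne x'$. Hence $(s,t)$ is injective, and it is a chart by invariance of domain. Shrink its image to a product of balls.

We have $s\notin\Pi_h$ exactly on the stars, and $t\notin\Pi_k$ exactly on the open facets. Thus $\Sigma$ corresponds to $D$.

\emph{Potential.} For $i\in I$ and $j\notin I$ define the continuous function
\[
L_{ij}=\sum_{\alpha\in I}(y_\alpha-y_i)(x_j-x_\alpha)-\varphi-x_j.
\]
By \eqref{eq:grad}, on $S_i\cup F_j$ it is the partial Legendre transform of $\varphi+x_j$ in the variables $\xi_\alpha$, $\alpha\in I\setminus\{i\}$. Its natural variables $y_\alpha-y_i$ and $x_j-x_\beta$ are unimodular linear transforms of $s$ and of $t$. So on this set $(s,t)$ is a smooth chart, and $L_{ij}$ is a local split Monge--Amp\`ere potential for $g$.

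Put $K=L_{01}$. We have $\sum_{\alpha\in I}(x_1-x_\alpha)=k-1-\sum t_\beta$, and $s_i=-h$ on $S_i$. Therefore
\[
K=L_{0j}+t_j\Big(\sum s_\alpha-1\Big)\ \text{ on }F_j,\qquad
K+hk=L_{i1}-s_i\Big(1+\sum t_\beta\Big)\ \text{ on }S_i .
\]
The correction terms are affine in $s$ and in $t$ separately. By Lemma \ref{lem:K}, $K$ defines a $(\sigma,\tau)$-solution with metric $g$.

\emph{Strictness.} The same formulas give
\begin{equation}\label{eq:Ks}
K_{s_\alpha}=x_1-x_\alpha,\qquad \wK_{t_\beta}=y_0-y_\beta .
\end{equation}
The right sides are continuous, so these identities hold on the whole chart. If the $C^1$ convex function $K(\cdot,t)$ were affine on a segment, then $K_s$ would be constant on it. But $(K_s,t)$ determines $x$, so this is impossible. Similarly $(s,\wK_t)$ determines $y$, so $\wK(s,\cdot)$ is strictly concave.
\end{proof}

By Theorem A, $g\ge c(ds^2+dt^2)$ near each point of $\Sigma$, and $d$ extends continuously to $B\times B$. A path that leaves such a chart from near its centre has a definite length. So the lower bounds in Theorem B(2) hold, and $d$ is a metric on $B$. As $B$ is compact, $d$ induces its usual topology and $(B,d)$ is the completion of $B^\circ$.

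We also obtain global cutoffs. For each compact $E\subset B^\circ$ there are $\chi_j\in C_c^\infty(B^\circ)$ with
\begin{equation}\label{eq:cut}
0\le\chi_j\le1,\qquad \chi_j=1\text{ on }E,\qquad\chi_j\to1\text{ a.e.},\qquad\int|\nabla\chi_j|^2d\nu\to0.
\end{equation}
Indeed, choose finitely many bump functions $\theta_a$, smooth in split charts and supported off $E$, so that near each point of $\Sigma$ one of them equals $1$. Their gradients are bounded. Take $\chi_j=\prod_a(1-\theta_a(1-\chi_{a,j}))$, with $\chi_{a,j}$ from Lemma \ref{lem:cap}.

\section{The Calabi--Yau metrics over $B^\circ$}\label{sec:reg}

Write $dd^c=2\sqrt{-1}\,\partial\bar\partial$. Li and Tosatti \cite{LT} proved that, for a polarized Calabi--Yau degeneration with positive-dimensional essential skeleton, the Ricci-flat metrics in $\lambda^{-1}c_1(L)$ have bounded diameter. Here the skeleton is $B$ \cite[\S7]{HJMM}. With the Bishop--Gromov inequality, this gives
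\begin{equation}\label{eq:BG}
\operatorname{diam}X_q\le C,\qquad \mu_q(B_r(z))\ge cr^{2n}\quad(z\in X_q,\ r\le1).
\end{equation}

\subsection{Charts}
Put $\hat x_\alpha(z)=-\lambda^{-1}\log(|z_\alpha|/\max_\beta|z_\beta|)$. Fix $i\ne j$ and an open set $Q\Subset O_i$. Use the coordinates
\[
\zeta_\alpha=\lambda^{-1}\log(z_\alpha/z_j)\quad(\alpha\ne i,j),\qquad \Re\zeta\in\xi(Q).
\]
Let $x=\pi^i(\zeta)\in Q$ be the point with $\xi(x)=\Re\zeta$. Normalize $\max_{\alpha\ne i}|z_\alpha|=1$, so that $|z_\alpha|=e^{-\lambda x_\alpha}$ for $\alpha\ne i$. The equation of $X_q$ becomes
\[
z_i=\gamma P(z),\qquad \gamma=q\Big/\prod_{\alpha\ne i}z_\alpha,\qquad|\gamma|=e^{-\lambda x_i}.
\]
For small $q$, Rouch\'e's theorem gives a unique root with $|z_i|\le1$, and $|z_i|\le C|\gamma|$. Thus $\xi(Q)+\sqrt{-1}\,(\R/2\pi\lambda^{-1}\Z)^n$ is a holomorphic chart on $X_q$. On it,
\begin{equation}\label{eq:xhat}
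\hat x_\alpha=x_\alpha\quad(\alpha\ne i),\qquad \hat x_i\ge x_i-C/\lambda.
\end{equation}
We regard functions on this chart as periodic functions of $\Im\zeta\in\R^n$.

Over compact subsets of a facet $F_l$ we have $P/z_l^{n+2}=1+O(e^{-c\lambda})$. There $\hat x=x+O(e^{-c\lambda})$, and the different maps $\pi^i$ agree up to $O(e^{-c\lambda})$ with all derivatives. Patch them by convex combinations in the facets, using a fixed partition of unity. This gives a map $\pi_q$ which, over any compact subset of $B^\circ$ and for small $q$, is a torus bundle exponentially close to each $\pi^i$.

Let $\Omega_q$ be the residue volume form. In our chart,
\[
\Omega_q=\pm J_q\bigwedge_{\alpha\ne i,j}d\log(z_\alpha/z_j),\qquad J_q=(1-\gamma\,\partial_iP)^{-1}=1+O(e^{-c\lambda}).
\]
With the convention $|d\log z|^2=d\log|z|\,d\arg z$, its total mass is
\begin{equation}\label{eq:mass}
\int_{X_q}|\Omega_q|^2=(1+o(1))(2\pi\lambda)^n\vol B.
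\end{equation}
To check this standard fact, consider a point of $X_0$ where exactly $l$ coordinates vanish.

If $P\ne0$ at the point, then $X_q=\{w_1\cdots w_l=q\}$ in local coordinates, and the nearby mass is $O(\lambda^{l-1})$. The case $l=n+1$ occurs only at the $n+2$ coordinate points. Each of these contributes $(1+o(1))(2\pi\lambda)^n/n!$.

If $P=0$ at the point, then $l\le n$, and admissibility gives coordinates with $X_q=\{w_1\cdots w_l=qw_{l+1}\}$. The nearby mass is at most
\[
C|q|^{-2}\vol\{w\in\C^l:\ |w_a|\le1,\ |w_1\cdots w_l|\le|q|\}=O(\lambda^{l-1}).
\]
This proves \eqref{eq:mass}. These local forms also show that $X_q$ is smooth.

Since $\int\omega_q^n/n!=(2\pi/\lambda)^n\vol B$, any local potential $v$ of $\omega_q$ in our chart satisfies
\begin{equation}\label{eq:MA}
\det(4v_{\alpha\bar\beta})=\kappa_q|J_q|^2,\qquad\text{with constants }\kappa_q\to1.
\end{equation}
In particular, $\mu_q$ is $1+o(1)$ times the product of $\nu$ and Haar probability measure there.

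\subsection{Convergence of potentials}
On $\C^{n+2}\setminus\{0\}$ define
\[
\Phi(z)=\max_{y\in B}\Big(\lambda^{-1}\sum_\alpha y_\alpha\log|z_\alpha|-\varphi^*(y)\Big),\qquad 0\log0:=0.
\]
The expression in brackets is jointly upper semicontinuous. For fixed $y$ it is plurisubharmonic and continuous with values in $[-\infty,\infty)$. So $\Phi$ is finite, continuous and plurisubharmonic. Also $\Phi(az)=\Phi(z)+\lambda^{-1}\log|a|$. Hence $\omega_q'=dd^c\Phi$ is a positive current on $X_q$ in the class of $\omega_q$.

In a chart, evaluate $\Phi$ at the representative with $z_j=1$. Then $\Phi=x_j+\max_y(-\hat x\cdot y-\varphi^*(y))$. Over compact subsets of $S_i$, \eqref{eq:xhat} shows that $\hat x_i$ is the strictly largest coordinate for small $q$. Any maximizer then has $y_i=0$, since otherwise exchanging $y_i$ with a zero coordinate would increase the value. Using (F1) and (F2), we get
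\begin{equation}\label{eq:Phi}
\begin{aligned}
\Phi&=u(\Re\zeta)&&\text{over compact subsets of }S_i,\\
\Phi&=u(\Re\zeta)+O(e^{-c\lambda})&&\text{over compact subsets of }O_i.
\end{aligned}
\end{equation}
The second line uses $\hat x=x+O(e^{-c\lambda})$ over the facets.

Write $\omega_q=\omega_q'+dd^c\psi_q$, with $\psi_q$ continuous and $\min\psi_q=0$.

\begin{prop}\label{prop:C0}
We have $\psi_q\to0$ uniformly over compact subsets of $B^\circ$.
\end{prop}

\begin{proof}
\emph{Step 1.} Since $\omega_q'\ge0$, we have $\Delta_{\omega_q}\psi_q\le n$ weakly. Let $z$ be a minimum point of $\psi_q$. The heat flow of $\psi_q$ at time $r^2$ is at most $nr^2$ at $z$. As the Ricci curvature vanishes, the heat kernel based at $z$ at that time is at least $c/\mu_q(B_r(z))$ on $B_r(z)$ \cite{LY}. So the average of $\psi_q$ on $B_r(z)$ is at most $Cr^2$. By \eqref{eq:BG},
\begin{equation}\label{eq:mean}
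\int\psi_q\,d\mu_q\le C,\qquad \mu_q\{\psi_q\le Cr^2\}\ge cr^{2n}\quad(r\le1).
\end{equation}

\emph{Step 2.} The local potentials $v_q=\Phi+\psi_q$ are plurisubharmonic and bounded in $L^1_{loc}$. Given a sequence $q\to0$, pass to a subsequence along which they converge in $L^1_{loc}$ in all charts. The periods tend to zero, so the plurisubharmonic limits are independent of $\Im\zeta$. They are therefore locally convex, hence continuous, functions of $\xi$. By \eqref{eq:Phi}, $\psi_q$ converges in $L^1_{loc}$ to a continuous function $\psi_\infty\ge0$ on $B^\circ$.

\emph{Step 3.} Let $M_q=\int\omega_q^n$. By \eqref{eq:Phi}, over compact subsets of the stars the probability measure $(\omega_q')^n/M_q$ is the product of $\nu$ and Haar measure. The stars have full $\nu$-measure. So $(\omega_q')^n/M_q-\mu_q\to0$ in total variation. Integration by parts for bounded potentials \cite{BT} gives
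\begin{align*}
\int e^{-\psi_q}d\psi_q\wedge d^c\psi_q\wedge(\omega_q')^{n-1}
&\le\sum_{a=0}^{n-1}\int e^{-\psi_q}d\psi_q\wedge d^c\psi_q\wedge\omega_q^a\wedge(\omega_q')^{n-1-a}\\
&=\int e^{-\psi_q}\big(\omega_q^n-(\omega_q')^n\big)=o(M_q).
\end{align*}
Thus the gradient of $e^{-\psi_q/2}$ tends to zero in $L^2_{loc}$ over each $S_i$. So $\psi_\infty$ is constant on each $S_i$. These finitely many sets have dense union in the connected space $B^\circ$, so the continuous function $\psi_\infty$ is constant.

\emph{Step 4.} It follows that $\psi_q-\psi_\infty\to0$ in $\mu_q$-measure on $X_q$. By \eqref{eq:mean}, $\psi_\infty\le Cr^2$ for every $r\le1$, so $\psi_\infty=0$. Hartogs' lemma now gives $\limsup\sup_E(v_q-u)\le0$ on compact sets $E$ in the charts. Together with $\psi_q\ge0$ and \eqref{eq:Phi}, this gives uniform convergence. The sequence was arbitrary, so the proposition follows.
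\end{proof}

\subsection{Proof of Theorem B(4)}
We use Savin's theorem \cite{Sa} in the form given in \cite[\S2]{L1}. Let $u$ be a fixed smooth strictly plurisubharmonic solution of $\det(4u_{\alpha\bar\beta})=1$ on a ball. If smooth plurisubharmonic functions converge uniformly to $u$, and their Monge--Amp\`ere determinants converge smoothly to that of $u$, then they converge smoothly on smaller balls. By \eqref{eq:MA} and Proposition \ref{prop:C0}, we get $v_q\to u(\Re\zeta)$ in $C^\infty_{loc}$. So the Riemannian metrics converge to the semi-flat metric
\begin{equation}\label{eq:sf}
u_{\alpha\beta}\,(d\xi_\alpha d\xi_\beta+d\Im\zeta_\alpha\,d\Im\zeta_\beta).
\end{equation}

For the Fourier modes we prove uniform analyticity, by the standard parameter trick (cf.\ \cite{An}). Take a ball $U\subset\C^n=\R^{2n}$ of fixed small radius about a point $\zeta^0$, and $\theta\in C_c^\infty(U)$ with $\theta(\zeta^0)=1$. For small $a\in\R^{2n}$ put $\iota_a(\zeta)=\zeta+\theta(\zeta)a$. The function $w=v_q\circ\iota_a$ solves
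\[
\mathcal M_a(w)=\kappa_q|J_q|^2\circ\iota_a,\qquad w|_{\partial U}=v_q|_{\partial U},
\]
where $\mathcal M_a$ is the pulled-back Monge--Amp\`ere operator.

This operator is polynomial in $Dw,D^2w$ and rational in $a$. Since $J_q$ is holomorphic, the right side extends holomorphically to $a$ in a fixed ball in $\C^{2n}$, and it tends to $1$ in $C^{0,1/2}(\overline U)$ uniformly there. At $(a,w)=(0,u)$ the linearized Dirichlet problem is elliptic with no zeroth order term, so it is invertible on $C^{2,1/2}(\overline U)$.

The holomorphic implicit function theorem gives uniformly bounded solutions, holomorphic in $|a|<c$, with $c$ independent of small $q$. For real $a$ they equal $v_q\circ\iota_a$ by local uniqueness. Evaluating at $\zeta^0$ shows that $a\mapsto v_q(\zeta^0+a)$ has a uniformly bounded holomorphic extension to $|a|<c$. The constants are uniform when $\Re\zeta^0$ lies in a compact set. By Cauchy's estimates the same holds for the second derivatives of $v_q$.

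These functions have period $2\pi/\lambda$ in $\Im\zeta$. In the integral that defines the coefficient of $e^{\sqrt{-1}\lambda m\cdot\Im\zeta}$, shift the contour by a fixed imaginary multiple of $m/|m|$. This gives the bound $Ce^{-c\lambda|m|}$. \qed

\section{Proof of Theorem B(3)}

By \eqref{eq:sf}, over compact subsets of $B^\circ$ the map $\pi_q$ is a Riemannian submersion up to a factor $1+o(1)$, and its fibres have diameter $O(1/\lambda)$. Lifting paths gives
\begin{equation}\label{eq:upper}
d_q(z,z')\le d(\pi_qz,\pi_qz')+o(1),
\end{equation}
uniformly over compact sets.

For the reverse inequality we use the segment inequality \cite[Theorem 2.11]{CC}. In view of \eqref{eq:BG}, it says that for $f\ge0$,
\[
\iint\Big(\int_{\gamma_{zz'}}f\Big)d\mu_q(z)\,d\mu_q(z')\le C_0\int f\,d\mu_q .
\]
Here $\gamma_{zz'}$ is the minimizing geodesic, unique for almost every pair, and $C_0$ is independent of $q$.

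Let $p,p'\in B^\circ$, and let $U,U'\Subset B^\circ$ be the balls of small radius $r$ about them. By \eqref{eq:cut} there is $\chi\in C_c^\infty(B^\circ)$, equal to $1$ on $U\cup U'$, with $C_0\int|\nabla\chi|\,d\nu<\nu(U)\nu(U')$. Extend $\chi\circ\pi_q$ by zero and take $f=|\nabla(\chi\circ\pi_q)|$. For small $q$ we obtain $z$ over $U$ and $z'$ over $U'$ with $\int_{\gamma_{zz'}}f<1$.

Along this geodesic $\chi\circ\pi_q$ stays positive, so the geodesic stays over the compact set $\operatorname{supp}\chi$. Projecting it gives $d(\pi_qz,\pi_qz')\le(1+o(1))d_q(z,z')$. With \eqref{eq:upper}, the distance between the fibres over $p$ and $p'$ is at least $d(p,p')-4r-o(1)$. Letting $r\to0$ and using finite nets, we conclude that
\[
d_q(z,z')-d(\pi_qz,\pi_qz')\to0
\]
uniformly over compact subsets of $B^\circ$.

Finally, given $r>0$, choose a compact $E\subset B^\circ$ that is $r$-dense in $B$ and has $\nu(B\setminus E)<cr^{2n}/2$, with $c$ from \eqref{eq:BG}. For small $q$, the complement of $\pi_q^{-1}(E)$ has measure less than $cr^{2n}$. So $\pi_q^{-1}(E)$ is $r$-dense in $X_q$. Also $(\pi_q)_*\mu_q=(1+o(1))\nu$ on $E$. This proves measured Gromov--Hausdorff convergence. \qed

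\section{Logarithmic bounds and the dimension of $\Sigma$}

By Theorem B(3) and the stability of the curvature-dimension condition \cite{AGS,EKS}, $(B,d,\nu)$ is an $\mathrm{RCD}^*(0,2n)$ space. Since $\nu(\Sigma)=0$, its Dirichlet form is $\int_{B^\circ}|\nabla f|_g^2\,d\nu$, by locality. On such a space the heat kernel satisfies
\[
|\nabla p_\varepsilon(x,\cdot)|(x')\le C\varepsilon^{-1/2}\,\nu(B_{\sqrt\varepsilon}(x))^{-1}e^{-d(x,x')^2/5\varepsilon},
\]
by \cite{JLZ}. With volume doubling, this gives the following bounds for the heat semigroup $H_\varepsilon$:
\begin{equation}\label{eq:heat}
\|\nabla H_\varepsilon\eta\|_{L^1}\le C\varepsilon^{-1/2}\|\eta\|_{L^1},\qquad
\operatorname{Lip}(H_\varepsilon\eta)\le C\varepsilon^{-1/2}\|\eta\|_{L^\infty}.
\end{equation}

\begin{lemma}\label{lem:log}
In a chart of Proposition \ref{prop:chart}, let $G$ be a component of $K_s$ or of $\wK_t$. Near the centre of the chart,
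\[
|G(p)-G(p')|\le C\,d(p,p')\log\frac1{d(p,p')}.
\]
\end{lemma}

\begin{proof}
By symmetry take $G=K_{s_a}$. It is continuous by \eqref{eq:Ks}, and locally Lipschitz off $D$. Shrink the chart so that $V,W\ge c$ on it. Off $D$, the function $k(t)$ is a maximum of harmonic functions with bounded gradients. So $\Delta k$ is a nonnegative measure there, and $|\nabla k|\le C$.

On $\{t\notin\Pi_k\}$, $G$ is harmonic by \eqref{eq:harm}. On $\{s\notin\Pi_h\}$ we have $G=\wK_{s_a}-h_ak$, where $\wK_{s_a}$ is harmonic and $h_a$ is locally constant. Hence $|\Delta G|\le C\Delta k$ as measures off $D$. For Lipschitz $\eta$ with compact support in the chart minus $D$, it follows that
\[
\Big|\int\langle\nabla G,\nabla\eta\rangle\Big|\le C\int|\eta|\,\Delta k=-C\int\langle\nabla|\eta|,\nabla k\rangle\le C\int|\nabla\eta|.
\]

Let $\theta(s,t)$ be a smooth bump function equal to $1$ near the centre, and put $f=\theta G$. The coordinates are harmonic with bounded gradients, so $|\nabla\theta|$ and $\Delta\theta$ are bounded. For Lipschitz $\eta$ with compact support in $B^\circ$,
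\[
\int\langle\nabla f,\nabla\eta\rangle=\int\langle\nabla G,\nabla(\theta\eta)\rangle+2\int G\langle\nabla\theta,\nabla\eta\rangle+\int G\eta\,\Delta\theta .
\]
Therefore
\begin{equation}\label{eq:dual}
\Big|\int\langle\nabla f,\nabla\eta\rangle\Big|\le C\int(|\eta|+|\nabla\eta|).
\end{equation}
Take $\eta=\chi_j^2f$, with $\chi_j$ from \eqref{eq:cut}. By Cauchy--Schwarz, $\int\chi_j^2|\nabla f|^2$ is bounded. So $\chi_jf$ is bounded in $W^{1,2}(B)$, and $f\in W^{1,2}(B)$. Applying \eqref{eq:dual} to $\chi_j\eta$ and letting $j\to\infty$ extends it to all Lipschitz $\eta$ on $B$.

For bounded $\eta$ and $\varepsilon\le1$, \eqref{eq:heat} and \eqref{eq:dual} give
\[
\Big|\int\eta\,\partial_\varepsilon H_\varepsilon f\Big|=\Big|\int\langle\nabla f,\nabla H_\varepsilon\eta\rangle\Big|\le C\varepsilon^{-1/2}\|\eta\|_{L^1}.
\]
Hence $\|H_\varepsilon f-f\|_\infty\le C\sqrt\varepsilon$. By \eqref{eq:heat} again, $H_{2\varepsilon}f-H_\varepsilon f=H_\varepsilon(H_\varepsilon f-f)$ has Lipschitz constant at most $C$. Summing over dyadic times gives $\operatorname{Lip}(H_\varepsilon f)\le C\log(2/\varepsilon)$. Now take $\varepsilon=d(p,p')^2$.
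\end{proof}

\begin{proof}[End of the proof of Theorem B]
\emph{Distances.} Let $p=(s,t)$ and $p'=(s',t)$ with $t\notin\Pi_k$, and write $d=d(p,p')$. By \eqref{eq:seg} and Lemma \ref{lem:log}, $d^2\le C|s-s'|\,d\log(1/d)$. Since $d\ge c|s-s'|$, this gives
\[
d\le C|s-s'|\log\frac1{|s-s'|}.
\]
The same holds in the $t$ direction. The triangle inequality and continuity give the upper bound for $d$ in (2).

\emph{Dimension.} The chart $(s,t)$ is thus Lipschitz for $d$, and its inverse is H\"older with every exponent less than $1$. So it preserves Hausdorff dimension. Since $D$ is a finite union of $(n-2)$-dimensional polyhedra, $\dim_H(\Sigma,d)=n-2$. This completes (1).

\emph{Coefficients.} Let $p$ be a point with $s\notin\Pi_h$ and $t\notin\Pi_k$, at small Euclidean distance $\rho$ from $D$. For a small fixed $c$, the $d$-ball of radius $r=c\rho$ about $p$ lies in the Euclidean ball of radius $\rho/2$. So it is relatively compact in $B^\circ$, and it misses at least one of $\{t\in\Pi_k\}$ and $\{s\in\Pi_h\}$. On it, either $K_{s_a}$ or $K_{s_a}+h_ak$ is harmonic, with $h_a$ constant in the second case. By Lemma \ref{lem:log}, this harmonic function has oscillation at most $Cr\log(1/r)$.

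Hessian metrics with constant determinant have nonnegative Ricci curvature \cite{Ca}. So the Cheng--Yau estimate \cite{CY} bounds the gradient of the harmonic function at $p$ by $C/r$ times its oscillation. As $|\nabla k|\le C$, we get
\[
V^{aa}=V^{-1}(\partial_sK_{s_a},\partial_sK_{s_a})\le|\nabla K_{s_a}|^2\le C\log^2(1/\rho).
\]
By continuity this holds at all nearby points off $D$. The bound for $W$ follows by symmetry. This completes (2).
\end{proof}

\end{document}
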